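\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\la}{\longrightarrow}
\newcommand{\RHom}{R\mathrm{Hom}}
\newcommand{\sHom}{R\mathcal{H}om}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\supp}{supp}
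\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\divi}{div}

\title{Fully faithful endofunctors of derived categories of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every fully faithful exact endofunctor of the bounded derived
category of a smooth complex projective surface is an equivalence. This is the
two-dimensional case of a conjecture stated by Canonaco and Stellari and by
Kuznetsov. We also prove the conjecture, in every dimension, for varieties whose
canonical or anticanonical class is semiample. Both results apply to varieties
that contain phantom categories. The proofs study the eigenvalues of a twisted
endomorphism of the Fourier--Mukai kernel.
\end{abstract}

\maketitle

In 1969 Ax \cite{ax} proved that an algebraic variety over $\C$ cannot be mapped
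injectively onto a proper subset of itself. The same question can be asked of
the bounded derived category $D(X)$ of a smooth projective variety: is every
fully faithful exact functor $D(X)\to D(X)$ an equivalence? In 1997 Orlov
\cite{orlov} showed that such a functor is given by a kernel on $X\times X$, and
in 1999 Bridgeland \cite{bridgeland} gave a criterion which settles the question
when $\omega_X$ is trivial. A positive answer for all $X$ was conjectured in 2011
by Canonaco and Stellari \cite[Conjecture 6.1]{cs}, who observed that it would
follow from the Noetherian conjecture for admissible subcategories. Kuznetsov
\cite[Section 2]{kuznetsov} was led to the same conjecture by the study of
spherical functors.

The orthogonal complement of the image of such a functor has zero Hochschild
homology and zero numerical Grothendieck group. So the conjecture holds whenever
$D(X)$ has no nonzero admissible subcategory with these properties. This covers
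the indecomposable derived categories, see \cite{ko}, and the del Pezzo surfaces,
by \cite{pirozhkov1}. As far as we know, all the cases established until now are
of this kind. But phantom subcategories, whose Hochschild homology and
Grothendieck group vanish, do exist. They were found on Barlow surfaces
\cite{bbks}, on products of surfaces of general type \cite{go}, and on the blow-up
of the plane at ten general points \cite{krah}. For further rational examples see
\cite{mxy}.

In this paper we prove the conjecture for all complex surfaces, theorem
\ref{surfaces}, and for the varieties of any dimension such that $K_X$ or $-K_X$
is semiample, theorem \ref{semiample}. The remaining cases, in dimension three
and higher, are left open.

The method comes from Kawamata's study of equivalences \cite{kawamata}. The kernel
$\cK$ of an equivalence $D(Y)\to D(X)$ satisfies
$\cK\otimes\omega_Y\simeq\cK\otimes\omega_X$, and so one can compare the two
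canonical classes on its support. For a fully faithful functor between varieties
of the same dimension there is only a morphism
$\theta:\cK\otimes\omega_Y\to\cK\otimes\omega_X$. We treat $\theta$ as a Higgs
field and work on its spectral variety $S$, where it becomes a section $\lambda$
of a line bundle. Two facts about $\lambda$ drive the proofs. Its zeros determine
which skyscraper sheaves lie in the image of the functor, and it is not
identically zero on some component of $S$ that dominates both $X$ and $Y$.
The assumption $X\simeq Y$ is then used through finite counts, of
plurigenera, of antiplurigenera and of Picard numbers.

In section \ref{prelim} we construct $\theta$. The spectral variety is introduced
in section \ref{spectral}, where the two facts above are proved as propositions
\ref{criterion} and \ref{principal}. The semiample case follows in section
\ref{semi}. In section \ref{complexes} we prove two lemmas on surfaces, both
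essentially known: an inequality of Mukai type, and a theorem of Pirozhkov on
admissible subcategories supported on curves. Section \ref{mainproof} contains
the proof for surfaces. We show there that, outside the semiample case, the
functor sends a general point to a point and induces an isomorphism of
surfaces, and that the curves supporting the complement of its image cannot be
$K$-negative. Section \ref{remarks} discusses the limits of the argument.

\smallskip \emph{Notation and terminology.} We work over $\C$. Functors are exact
and $\C$-linear. Tensor products, duals, direct and inverse images, and
restrictions of complexes are derived. We write $\hom$ and $\ext^i$ for the
dimensions of $\Hom$ and $\Ext^i$. Points are closed, and a ``general'' point is
a point of a suitable dense Zariski open subset. For standard facts on derived
categories we refer to \cite{huybrechts}, and on surfaces to \cite{bhpv}.

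\bigskip
\section{Categorical preliminaries}
\label{prelim}
\medskip

Throughout the paper $X$ and $Y$ are connected smooth projective varieties of the
same dimension $n\ge 1$, and $\Phi:D(Y)\to D(X)$ is a fully faithful functor. We
keep two letters even when $X\simeq Y$, in order to tell the source from the
target. Let $p$ and $q$ be the projections of $Y\times X$ onto $Y$ and $X$. By
\cite{orlov} and \cite{bvdb} there is $\cK\in D(Y\times X)$ such that
$$
\Phi=\Phi_\cK:=q_*(p^*(-)\otimes\cK).
$$
The left adjoint $\Phi^*$ and the right adjoint $\Phi^!$ have the kernels
$$
\cK_L=\cK^\vee\otimes q^*\omega_X[n],\qquad
\cK_R=\cK^\vee\otimes p^*\omega_Y[n].
$$
We denote by $P_y$ the restriction of $\cK$ to $\{y\}\times X$ and by $Q_x$ its
restriction to $Y\times\{x\}$. Thus $P_y=\Phi(\OO_y)$, and
\begin{equation}\label{ext}
\Ext^i(P_y,P_y)\simeq\textstyle\bigwedge^i T_yY .
\end{equation}

Let $\cB$ be the essential image of $\Phi$ and let
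$\cA=\{a\in D(X);\ \Hom(\cB,a)=0\}$. Every $E\in D(X)$ fits in a triangle
$b\to E\to a\to b[1]$ with $b\in\cB$, $a\in\cA$, and $E\in\cB$ if and only if
$\Hom(E,\cA)=0$. Both subcategories are closed under direct summands. They have
classical generators, because $D(X)$ and $D(Y)$ do \cite{bvdb}. The set
$$
\Sigma=\{x\in X;\ \OO_x\notin\cB\}
$$
is the support of a generator of $\cA$. Hence it is closed, it contains the
support of every object of $\cA$, and \emph{$\Phi$ is an equivalence if and only
if $\Sigma=\emptyset$.}

The units and the counits of the two adjunctions come from morphisms of kernels,
and the adjunction identities hold for the kernels themselves \cite{cw}. We write
$\circ$ for the convolution of kernels. The unit $\OO_\Delta\to\cK_R\circ\cK$ is
an isomorphism, since its cone induces the zero functor. Therefore
$\cK\circ(-)$ is fully faithful on kernels, and there is a unique morphism
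$$
\nu:\cK_R\la\cK_L
$$
such that $\cK\circ\nu$ is the composition
$\cK\circ\cK_R\to\OO_\Delta\to\cK\circ\cK_L$. For each $E\in D(X)$ it induces
$\nu_E:\Phi^!E\to\Phi^*E$, and $\Phi(\nu_E)$ is the composition
\begin{equation}\label{factor}
\Phi\Phi^!E\la E\la\Phi\Phi^*E .
\end{equation}
In particular $\nu_E$ is an isomorphism for $E\in\cB$, and $\nu\ne0$.

\begin{defn}
Let $\cL=p^*\omega_Y^{-1}\otimes q^*\omega_X$. We denote by
$$
\theta:\cK\la\cK\otimes\cL
$$
the morphism obtained from $\nu$ by dualizing, twisting and shifting. Its
restrictions are denoted by $\theta_y:P_y\to P_y\otimes\omega_X$ and
$\theta_x:Q_x\to Q_x\otimes\omega_Y^{-1}$.
\end{defn}

Here we have trivialized the fibres of $\omega_Y$ at $y$ and of $\omega_X$ at
$x$. Up to a twist and a shift, $\nu_{\OO_x}$ is the dual of $\theta_x$. The map
$\theta_y$ is the analogue of the map from a spherelike object to its Serre dual
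used in \cite{hkp}.

\begin{lem}\label{homs}
\begin{enumerate}
\item[(i)] For a line bundle $N$ on $Y$, every morphism $\cK\to\cK\otimes p^*N$
is the multiplication by a unique section of $N$.
\item[(ii)] For general $y\in Y$ we have $\theta_y\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
The complexes $p_*\sHom(\cK,\cK)$ and $p_*\sHom(\cK,\cK\otimes\cL)$ have the
fibres $\RHom(P_y,P_y)$ and $\RHom(P_y,P_y\otimes\omega_X)$. By \eqref{ext} and
Serre duality, in both cases the $i$-th cohomology of the fibre has dimension
$\binom ni$, for all $y$. So the cohomology sheaves of these complexes are
locally free, commute with base change, vanish in negative degrees, and have rank
one in degree zero. For the first complex the line bundle in degree zero is
trivialized by the identity, which gives (i). For the second one, $\theta$ is a
nonzero section of the line bundle in degree zero, with value $\theta_y$ at $y$.
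This gives (ii).
\end{proof}

\bigskip
\section{Spectral Variety}
\label{spectral}
\medskip

We first recall the spectral construction, cf.\ \cite{bnr}, in the form needed
for complexes. Let $L$ be a line bundle on a smooth projective variety $V$, let
$\pi:|L|\to V$ be its total space, and let $\lambda$ be the tautological section
of $\pi^*L$. Given $E\in D(V)$ and $\vartheta:E\to E\otimes L$, define
$\widetilde E$ by the triangle
$$
\pi^*(E\otimes L^{-1})\xrightarrow{\ \lambda-\vartheta\ }\pi^*E\la\widetilde E .
$$
The composition $E\to\pi_*\pi^*E\to\pi_*\widetilde E$ is an isomorphism, as one
checks on the cohomology sheaves. It identifies $\vartheta$ with the
multiplication by $\lambda$, since two consecutive maps of a triangle compose to
zero. We call $\supp\widetilde E$ the \emph{spectrum} of $(E,\vartheta)$. It is
finite over $V$, and its points over $v\in V$ are the eigenvalues of $\vartheta$
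on the cohomology of the fibre of $E$ at $v$. Thus it maps onto $\supp E$, and its
formation commutes with the restriction to smooth subvarieties. A decomposition
of the spectrum into disjoint closed sets splits $\widetilde E$, and hence splits
the pair $(E,\vartheta)$, into a direct sum. The map $\vartheta$ is an
isomorphism if and only if $\lambda$ has no zero on the spectrum.

\begin{defn}
The \emph{spectral variety} of $\Phi$ is the spectrum $S\subset|\cL|$ of
$(\cK,\theta)$, with its reduced structure. Its maps to $Y$ and $X$ are again
denoted by $p$ and $q$.
\end{defn}

So $S$ is projective, finite over $Y\times X$, and carries the section $\lambda$
of $p^*\omega_Y^{-1}\otimes q^*\omega_X$. The fibres $S_y=p^{-1}(y)$ and
$S_x=q^{-1}(x)$ are, as sets, the spectra of $(P_y,\theta_y)$ and
$(Q_x,\theta_x)$. Since $P_y$ is nonzero and indecomposable,
\begin{equation}\label{connected}
S_y\ \text{is nonempty and connected for every}\ y\in Y.
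\end{equation}

\begin{prop}\label{criterion}
For $x\in X$ the following conditions are equivalent:
\begin{enumerate}
\item[(i)] $x\notin\Sigma$.
\item[(ii)] $S_x$ is nonempty and connected, and $\lambda$ has no zero on it.
\item[(iii)] $S_x$ has a connected component on which $\lambda$ has no zero.
\end{enumerate}
\end{prop}

\begin{proof}
If $\OO_x\in\cB$, then $\nu_{\OO_x}$ is an isomorphism and so is $\theta_x$.
Moreover $\Phi\Phi^*\OO_x\simeq\OO_x$, so that $\Phi^*\OO_x=Q_x^\vee[n]$ is
nonzero and indecomposable. Thus (i) implies (ii), and (ii) clearly implies
(iii).

Assume (iii). Then $(Q_x,\theta_x)$ has a nonzero direct summand on which
$\theta_x$ is an isomorphism. Dualizing, we find $0\neq M\in D(Y)$ and morphisms
$$
M\la\Phi^!\OO_x\xrightarrow{\ \nu_{\OO_x}\ }\Phi^*\OO_x\la M
$$
whose composition is the identity. By \eqref{factor} the identity of $\Phi M$
factors through $\OO_x$. Hence $\Phi M$ is a nonzero direct summand of $\OO_x$,
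that is $\Phi M\simeq\OO_x$.
\end{proof}

The next proposition says that $\theta$ is far from nilpotent. Like Olander's
proof that embeddings cannot decrease the dimension \cite{olander}, it rests on
the fact that $\Phi$ does not kill the top self-extension of a point.

\begin{prop}\label{principal}
There is an irreducible component $S_0$ of $S$ such that $p(S_0)=Y$, $q(S_0)=X$,
and $\lambda$ is not identically zero on $S_0$.
\end{prop}

\begin{proof}
Let $y\in Y$ and let $u$ be a generator of $\Ext^n(\OO_y,\OO_y)$. Let $\mathbf E$
be a bounded complex of coherent sheaves on $|\cL|$ with cohomology supported in
$S$, and put $E=\pi_*\mathbf E\in D(Y\times X)$, $E_y=\Phi_E(\OO_y)$. We have the
morphisms $\Phi_E(u):E_y\to E_y[n]$ and $\lambda:E_y\to E_y\otimes\omega_X$. Set
$$
\tau_y(\mathbf E)=\tr\big(\lambda\circ\Phi_E(u)\big)\in H^n(X,\omega_X)=\C .
$$
A subcomplex of $\mathbf E$ defines a filtration of $E$, and both $\lambda$ and
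$\Phi_E(u)$ are then morphisms of the filtered derived category. The trace of a
filtered morphism between filtered perfect complexes is the sum of the traces on
the graded pieces \cite[V.3.7.7]{illusie}. Hence $\tau_y$ is a homomorphism on
the Grothendieck group $K_S$ of the coherent sheaves on $|\cL|$ supported in $S$.

The number $\tau_y(\widetilde\cK)$ is the Serre pairing of
$\theta_y\in\Hom(P_y,P_y\otimes\omega_X)$ with $\Phi(u)\in\Ext^n(P_y,P_y)$. Both
spaces have dimension one and $\Phi(u)\ne0$. So, by lemma \ref{homs} (ii),
\begin{equation}\label{nonzerotrace}
\tau_y(\widetilde\cK)\ne0\quad\text{for general } y.
\end{equation}

For an irreducible closed subset $Z\subset S$ choose a resolution of
singularities $V\to q(Z)$, and denote by $\rho:V\to X$ the resulting map. Let
$Z'$ be the irreducible component of $Z\times_XV$ that is birational to $Z$, and
let $\mathbf E_Z$ be the direct image of $\OO_{Z'}$ on $|\cL|$. The class
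$[\mathbf E_Z]-[\OO_Z]$ is a combination of classes of sheaves with support of
smaller dimension. By induction the $[\mathbf E_Z]$ generate $K_S$, and
$[\widetilde\cK]$ is a combination of finitely many of them.

If $\lambda$ vanishes on $Z$, then it acts by zero on $\mathbf E_Z$, and
$\tau_y(\mathbf E_Z)=0$. If $p(Z)\neq Y$, then $\tau_y(\mathbf E_Z)=0$ for
$y\notin p(Z)$. Suppose that $q(Z)\ne X$. Since $Z'$ is finite over $Y\times V$,
the direct image of $\OO_{Z'}$ on $Y\times V$ is a coherent sheaf $N$, and for
$E=\pi_*\mathbf E_Z$ we have $\Phi_E=\rho_*\Phi_N$. By generic flatness
$N_y=\Phi_N(\OO_y)$ is a sheaf for general $y$. As $V$ is smooth and projective
of dimension less than $n$,
$$
\Phi_N(u)\in\Ext^n_V(N_y,N_y)=0,
$$
and again $\tau_y(\mathbf E_Z)=0$. By \eqref{nonzerotrace} some $Z$ falls in none
of these three cases. We take for $S_0$ a component of $S$ containing it.
\end{proof}

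We fix such a component $S_0$. We shall also use the following observation.

\begin{lem}\label{product}
Let $Z\subset S$ be an irreducible closed subset on which $\lambda$ is not
identically zero. Suppose that its image in $Y\times X$ is a product $F\times G$.
\begin{enumerate}
\item[(i)] If $G$ is a curve, then $K_X\cdot G\ge0$.
\item[(ii)] If $G=X$, then $H^0(X,mK_X)\ne0$ for some $m>0$.
\item[(iii)] If $F=Y$, then $H^0(Y,-mK_Y)\ne0$ for some $m>0$.
\end{enumerate}
\end{lem}

\begin{proof}
For general $y\in F$, an irreducible component of $Z\cap S_y$ is finite and
surjective over $G$, and $\lambda$ restricts to a nonzero section of
$q^*\omega_X$ on it. Taking its degree gives (i) and taking its norm gives (ii).
The proof of (iii) is symmetric.
\end{proof}

\bigskip
\section{Semiample Canonical Class}
\label{semi}
\medskip

An equivalence identifies the canonical rings and the anticanonical rings, see
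\cite[Chapter 6]{huybrechts} and \cite{toda}. For an embedding we get injections,
in opposite directions.

\begin{lem}\label{transfer}
Let $m>0$.
\begin{enumerate}
\item[(i)] There is an injective linear map $H^0(X,-mK_X)\to H^0(Y,-mK_Y)$,
$s\mapsto s'$, such that $\lambda^m\,q^*s=p^*s'$ on $S$.
\item[(ii)] If $\Sigma\ne X$, there is an injective linear map
$H^0(Y,mK_Y)\to H^0(X,mK_X)$, $t\mapsto t'$, such that
$\lambda^m\,p^*t=q^*t'$ on $S_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The product $q^*s\cdot\theta^m$ is a morphism
$\cK\to\cK\otimes p^*\omega_Y^{-m}$. By lemma \ref{homs} (i) it is the
multiplication by a section $s'$. Then $\lambda^mq^*s-p^*s'$ annihilates the
cohomology sheaves of $\widetilde\cK$, so it vanishes on $S$. If $s\ne0$, then
$\lambda^mq^*s$ is not identically zero on $S_0$, and $s'\neq0$.

(ii) The product $\lambda^mp^*t$ is a section of $q^*\omega_X^m$ on $S$. For
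$x\notin\Sigma$ it is constant on $S_x$, which is projective and connected by
proposition \ref{criterion}. Its pull-back to the normalization of $S_0$ descends
to the Stein factorization $X'\to X$ of that normalization. Let $t'$ be its
trace from $X'$ to $X$, divided by the degree. Then $\lambda^mp^*t=q^*t'$ over a
general point of $X$, and hence on all of $S_0$. The injectivity follows as in
(i).
\end{proof}

\begin{thm}\label{semiample}
Let $X$ be a connected smooth projective variety such that $K_X$ or $-K_X$ is
semiample. Then every fully faithful endofunctor of $D(X)$ is an equivalence.
\end{thm}

By the base point free theorem and by the abundance theorem for threefolds, this
applies to the following varieties.

\begin{cor}
Every fully faithful endofunctor of $D(X)$ is an equivalence if $K_X$ or $-K_X$
is nef and big, or if $K_X$ is nef and $\dim X\le3$.
\end{cor}

\begin{proof}[Proof of theorem \ref{semiample}]
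Let $Y\simeq X$. Then the maps of lemma \ref{transfer} are injections between
spaces of the same finite dimension, so they are bijective.

Suppose that $|-mK_Y|$ has no base point. At each point of $S$ some $p^*s'$ does
not vanish, so $\lambda$ has no zero on $S$. Since $q(S)=X$, proposition
\ref{criterion} gives $\Sigma=\emptyset$.

Suppose that $|mK_Y|$ has no base point. On a curve contained in a fibre $S_x$,
the section $\lambda$ belongs to a line bundle of degree at most zero, because
$K_Y$ is nef. So on each irreducible curve of $S_x$ it vanishes either everywhere
or nowhere. Two points of a connected component of $S_x$ are joined by a chain of
curves, and therefore the same alternative holds on each connected component. By
proposition \ref{criterion},
\begin{equation}\label{nef}
X\setminus\Sigma=q\big(S\setminus\{\lambda=0\}\big).
\end{equation}
In particular $\Sigma\neq X$ by proposition \ref{principal}, and lemma
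\ref{transfer} (ii) applies. At each point of $S_0$ some $q^*t'$ does not vanish,
so $\lambda$ has no zero on $S_0$. Since $q(S_0)=X$, \eqref{nef} gives
$\Sigma=\emptyset$.
\end{proof}

\bigskip
\section{Complexes on Surfaces}
\label{complexes}
\medskip

From now on $n=2$. Let $H$ be a coherent sheaf on $X$ and let $G_1,\dots,G_k$ be
the irreducible curves whose generic points are associated to $H$. For
$0\le j\le k$ let $H_j\subset H$ be the subsheaf of sections supported on the
union of $G_1,\dots,G_j$ and of a finite set. For $j\ge1$ the quotient
$H_j/H_{j-1}$ is pure of dimension one with support $G_j$. We call these
quotients the \emph{factors} of $H$. The factors of $E\in D(X)$ are those of all
its cohomology sheaves, for some fixed orderings of the curves. A morphism
$E\to E\otimes\omega_X$ induces a morphism $M\to M\otimes\omega_X$ for each
factor $M$.

The first assertion below is the inequality of Mukai \cite{mukai}, as used by
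Bridgeland and Maciocia \cite{bm}.

\begin{lem}\label{mukai}
Let $E\in D(X)$ and $\vartheta:E\to E\otimes\omega_X$.
\begin{enumerate}
\item[(i)] We have $\sum_M\ext^1(M,M)\le\ext^1(E,E)$, where $M$ runs over the
factors of $E$.
\item[(ii)] If $M$ is a factor with support $G$ and $c_1(M)=rG$, then
$$
\ext^1(M,M)=\hom(M,M)+\hom(M,M\otimes\omega_X)+r^2G^2 .
$$
\item[(iii)] Let $\Gamma$ be a one-dimensional irreducible component of the
spectrum of $(E,\vartheta)$ on which $\lambda$ is not identically zero. Then $E$
has a factor $M$ with support $\pi(\Gamma)$ and $\Hom(M,M\otimes\omega_X)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The spectral sequence
$$
E_2^{a,b}=\bigoplus_i\Ext^a(\cH^i(E),\cH^{i+b}(E))\ \Longrightarrow\
\Ext^{a+b}(E,E)
$$
is concentrated in $0\le a\le2$, so the term $E_2^{1,0}$ survives. Hence
$\sum_i\ext^1(\cH^i(E),\cH^i(E))\le\ext^1(E,E)$. Next, let
$0\to H'\to H\to H''\to0$ be an exact sequence of sheaves with
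$\Hom(H',H'')=0$ and $\Ext^2(H'',H')=0$. In the spectral sequence of this
filtration the term $\Ext^1(H',H')\oplus\Ext^1(H'',H'')$ is joined by
differentials only to these two groups. So it is a subquotient of $\Ext^1(H,H)$.
We apply this successively to $H_0\subset H$ and to
$H_j/H_{j-1}\subset H/H_{j-1}$. In each case the subsheaf has no nonzero map to
the quotient, nor to the quotient twisted by $\omega_X$. By Serre duality these
are the two required vanishings.

(ii) This is the Riemann--Roch formula $\chi(M,M)=-c_1(M)^2$, combined with Serre
duality.

(iii) The curve $\Gamma$ is a component of the support of some
$\cH^i(\widetilde E)$. The subsheaf of sections supported on $\Gamma$ is nonzero
at the generic point of $\Gamma$, and $\lambda$ is invertible there. Its direct
image is a subsheaf of $\cH^i(E)$ with support $\pi(\Gamma)$ on which $\vartheta$
is generically injective. So $\vartheta$ is nonzero on the factor of $\cH^i(E)$
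with this support.
\end{proof}

The next lemma is a case of a theorem of Pirozhkov \cite{pirozhkov2}; see also
\cite{krishna} for its use in excluding phantoms with proper support. We include
a proof, which follows the method of Kawatani and Okawa \cite{ko}.

\begin{lem}\label{negative}
If $\Sigma\ne\emptyset$ and $\Sigma\ne X$, then $\Sigma$ contains an irreducible
curve $C$ with $K_X\cdot C<0$.
\end{lem}

\begin{proof}
Suppose not, and fix $x\in\Sigma$. On each irreducible curve $C\subset\Sigma$
choose $K_X\cdot C$ smooth points of $\Sigma$ different from $x$, and through
each of them a small analytic disc transverse to $\Sigma$. Let $U$ be a small
open neighbourhood of $\Sigma$, in the classical topology, that retracts by
deformation onto $\Sigma$. The discs define an effective divisor $D$ on $U$ with
$x\notin D$. The line bundle $\cM=\omega_U(-D)$ has degree zero on every curve
of $\Sigma$, so $c_1(\cM)=0$ in $H^2(U,\Z)=H^2(\Sigma,\Z)$. Thus
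$\cM=\exp(\alpha)$ for some $\alpha\in H^1(U,\OO_U)$. The line bundles
$\cM_t=\exp(t\alpha)$, $t\in\C$, form a holomorphic family.

By GAGA, the objects of $D(X)$ supported in $\Sigma$ form the same category as
the bounded complexes on $U$ with coherent analytic cohomology supported in
$\Sigma$. So we may tensor them by $\cM_t$. Let $A$ and $B$ be classical
generators of $\cA$ and $\cB$. The complex $\RHom(B,A\otimes\cM_t)$ vanishes for
$t=0$. Since $\Sigma$ is compact, it vanishes for all small $t$, by Grauert's
direct image theorem. Thus $\cA\otimes\cM_t\subset\cA$ for small $t$. Writing
$\cM=\cM_{1/k}^{\otimes k}$ with $k$ large, we get $\cA\otimes\cM\subset\cA$.

Consider the triangle
$$
b\la\OO_x\la a\xrightarrow{\ f\ }b[1],\qquad b\in\cB,\ a\in\cA .
$$
Both $a$ and $b$ are supported in $\Sigma$. The product of $f$ by the section of
$\OO_U(D)=\omega_U\otimes\cM^{-1}$ defining $D$ lies in
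$$
\Ext^1(a\otimes\cM,\,b\otimes\omega_X)\simeq\Ext^1(b,\,a\otimes\cM)^*=0 .
$$
Hence $f$ vanishes on $U\setminus D$, and $\OO_x\simeq a\oplus b$ there. So one
of $a$, $b$ coincides with $\OO_x$ near $x$, and then it has $\OO_x$ as a direct
summand on $X$. But $\OO_x\notin\cB$ since $x\in\Sigma$. Also $\OO_x\notin\cA$,
since $q(S)=X$ shows that $x\in\supp P_y$ for some $y$. This is a contradiction.
\end{proof}

\bigskip
\section{Proof of the Conjecture for Surfaces}
\label{mainproof}
\medskip

\begin{thm}\label{surfaces}
Let $X$ be a connected smooth projective surface. Then every fully faithful
endofunctor of $D(X)$ is an equivalence.
\end{thm}

A nonzero full exact functor on $D(X)$ is faithful, by \cite{cos}. Together with
theorem \ref{semiample} this gives the conjecture in the form in which it is
stated in \cite{cs}.

\begin{cor}
Let $X$ be a connected smooth projective variety. Suppose that $\dim X=2$, or
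that $K_X$ or $-K_X$ is semiample. Then every nonzero full endofunctor of $D(X)$
is an equivalence.
\end{cor}

Applying the two theorems to a composition of embeddings we also get the
following.

\begin{cor}
Let $X$ be as above and let $X'$ be a smooth projective variety. If there are
fully faithful functors $D(X)\to D(X')$ and $D(X')\to D(X)$, then both are
equivalences. In particular, the existence of an embedding is a partial order on
the derived categories of connected smooth projective surfaces, taken up to
equivalence.
\end{cor}

\begin{proof}[Proof of theorem \ref{surfaces}]
Let $Y\simeq X$. By theorem \ref{semiample} we may assume that
\begin{equation}\label{assumption}
\text{neither $K_X$ nor $-K_X$ is semiample.}
\end{equation}
In particular $K_X$ is not torsion, so $K_X$ and $-K_X$ cannot both have an
effective positive multiple. By lemma \ref{product}, every component of $S$ on
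which $\lambda$ is not identically zero has dimension at most $3$. Thus
$\dim S_0$ is $2$ or $3$.

We shall use the following standard description of $S_y$ for general $y$. Its
irreducible components are those of the sets $Z\cap S_y$, where $Z$ runs over the
components of $S$ that dominate $Y$. A component of $Z\cap S_y$ has dimension
$\dim Z-2$, and $\lambda$ vanishes identically on it only if it does so on $Z$.
If $\dim Z=3$ and $q(Z)=X$, then its image in $X$ is a general member of an
irreducible family of curves covering $X$.

\begin{lem}\label{dimension2}
We have $\dim S_0=2$.
\end{lem}

\begin{proof}
Suppose that $\dim S_0=3$. If $-K_X$ has an effective positive multiple, fix
$0\ne s\in H^0(X,-mK_X)$ and let $s'$ be given by lemma \ref{transfer} (i). Let
$y\in Y$ be general, with $s'(y)\ne0$ if $s$ has been chosen. Let $\Gamma$ be a
component of $S_0\cap S_y$ and put $G=q(\Gamma)$. Then $G^2\ge0$ because $G$
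moves, and $K_X\cdot G\ge0$ because $\lambda$ is not zero on $\Gamma$.

\smallskip
\emph{The curve $G$ is a fibre of a genus one fibration.} By lemma \ref{mukai}
(iii), $P_y$ has a factor $M$ with support $G$ and
$\Hom(M,M\otimes\omega_X)\neq0$. Since $\ext^1(P_y,P_y)=2$, parts (i) and (ii) of
the same lemma give
\begin{equation}\label{tight}
G^2=0,\qquad\hom(M,M)=\hom(M,M\otimes\omega_X)=1,\qquad\ext^1(M,M)=2,
\end{equation}
and $\ext^1(M',M')=0$ for every other factor $M'$. By lemma \ref{mukai} (ii)
again, the support of any other factor has negative self-intersection.

As $G^2=0$, the curves of the family to which $G$ belongs are pairwise disjoint.
They are therefore the general fibres of a fibration $f:X\to B$ over a smooth
curve, and $G$ is smooth. A local parameter of $B$ at $f(G)$ defines a nilpotent
endomorphism of $M$, which is zero by \eqref{tight}. So $M$ is a vector bundle
on $G$. We have $\omega_X|_G\simeq\omega_G$, and $H^0(G,\omega_G)$ embeds in
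$\Hom(M,M\otimes\omega_X)$. Thus the genus of $G$ is at most one. It equals one
since $K_X\cdot G\ge0$.

\smallskip
\emph{The support of $P_y$ is $G$.} Let $\Gamma_1$ be the union of those
components of $S_y$ that lie over $G$ and on which $\lambda$ is not identically
zero. They are curves, by \eqref{connected}. Since $K_X\cdot G=0$, the section
$\lambda$ has no zero on $\Gamma_1$. Suppose that $S_y\ne\Gamma_1$. By
\eqref{connected} another component $\Gamma'$ of $S_y$ meets $\Gamma_1$. Then
$\lambda$ is not identically zero on $\Gamma'$, so $\Gamma'$ comes from a
three-dimensional component $Z$ of $S$, and $C=q(\Gamma')$ is a curve different
from $G$ that meets $G$. By lemma \ref{mukai} (iii), $C$ supports a factor of
$P_y$, and so $C^2<0$. Hence $Z$ does not dominate $X$, and its image in
$Y\times X$ is $Y\times C$.

By lemma \ref{product} (iii), a positive multiple of $-K_Y$ is effective. As
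$X\simeq Y$, the section $s$ has been chosen. Let $D=\divi s$ and $D'=\divi s'$.
We have $D\ne0$ because $K_X$ is not torsion. The identity
\begin{equation}\label{identity}
\lambda^mq^*s=p^*s'\quad\text{on } S
\end{equation}
and $s'(y)\ne0$ show that $D$ is disjoint from $G\cup C$. So $D$ is contained in
fibres of $f$, and it contains no whole fibre, since $C$ meets every fibre. By
Zariski's lemma the intersection form is negative definite on the components of
$D$. Consequently $|-mK_X|=\{D\}$. An isomorphism $X\simeq Y$ thus carries $D$ to
$D'$, and the intersection form is negative definite on the components of $D'$
as well.

The set $S_0\cap p^{-1}(D')$ has dimension at most $2$. So, for general
$x'\in X$, the set $S_0\cap S_{x'}$ is a curve whose image in $Y$ has no
component in common with $D'$. Take $x\in D$ and an irreducible curve
$\Delta\subset X$ through $x$ and such a point $x'$. Let $T$ be the normalization
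of a component of $S_0\cap q^{-1}(\Delta)$ that dominates $\Delta$. It is a
surface fibred over the normalization of $\Delta$, and the direct images in $Y$
of its fibres are numerically equivalent nonzero effective divisors. Let $N$ be
one of them lying over $x$, and $N'$ a general one. By \eqref{identity}, $N$ is
supported in $D'$, while $N'$ has no component in $D'$. Hence
$N^2=N\cdot N'\ge0$, which contradicts the negative definiteness. This proves
that $S_y=\Gamma_1$, and $\supp P_y=G$.

\smallskip
\emph{Conclusion.} Now $M$ is the only factor of $P_y$, and
$c_1(P_y)=\pm c_1(M)$ is not numerically trivial. Let $N(X)$ be the quotient of
$K_0(X)\otimes\Q$ by the kernel of the Euler form $\chi$. Having adjoints, $\Phi$
induces a map $N(Y)\to N(X)$. It preserves $\chi$, so it is injective, and it is
bijective because $X\simeq Y$. The operator $\sigma$ of multiplication by the
canonical bundle is determined by $\chi(a,b)=\chi(b,\sigma a)$, and therefore it
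commutes with this map. We have
$$
(\sigma-1)^2a=\rk(a)\,K_X^2\,[\OO_x],\qquad a\in N(X),
$$
and similarly on $Y$. If $K_X^2\ne0$, it follows that $[P_y]=\Phi[\OO_y]$ is a
multiple of $[\OO_x]$, which is not the case. So $K_X^2=0$.

A relatively minimal genus one fibration has $K^2=0$, and a blow-up decreases
$K^2$. Thus $f$ is relatively minimal. By Kodaira's canonical bundle formula, a
positive multiple of $K_X$ is the pull-back of a divisor on $B$. If this divisor
has nonzero degree, then $K_X$ or $-K_X$ is semiample. If it has degree zero,
then $K_X$ is numerically trivial, and hence torsion by the classification of
surfaces. Both possibilities contradict \eqref{assumption}.
\end{proof}

\begin{lem}\label{nozero}
For general $y$ the fibre $S_y$ is a single point, which lies in $S_0$. Moreover
$\Sigma\ne X$, and $\lambda$ has no zero on $S_0$.
\end{lem}

\begin{proof}
By lemma \ref{dimension2}, for general $y$ the points of $S_0\cap S_y$ are
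isolated in $S_y$. So $S_y$ is one point, by \eqref{connected}. Then $P_y$ is
supported at one point. It has only scalar endomorphisms and no negative
self-extensions, so it is a shift of a skyscraper sheaf
\cite[Lemma 4.5]{huybrechts}. In particular $\Sigma\ne X$. Distinct points $y$
give distinct skyscraper sheaves, as $\Phi$ is fully faithful. Therefore both
$p:S_0\to Y$ and $q:S_0\to X$ are birational.

Let $W\to S_0$ be a resolution of singularities and write
$$
K_W=p^*K_Y+E_p=q^*K_X+E_q .
$$
The divisors $E_p$ and $E_q$ are effective, and their supports are the
exceptional loci of $W\to Y$ and $W\to X$. The divisor $\Lambda$ of $\lambda$ on
$W$ is effective and linearly equivalent to $E_p-E_q$. An effective exceptional
divisor is the only member of its linear system, so
$$
E_p=E_q+\Lambda .
$$
Thus every curve contracted by $W\to X$ is contracted by $W\to Y$. The two
morphisms contract the same number of curves, since $X$ and $Y$ have the same
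Picard number. Hence they contract the same curves, and they differ by an
isomorphism $Y\to X$. This gives $E_p=E_q$ and $\Lambda=0$.
\end{proof}

We can now finish the proof of the theorem. Let $C\subset\Sigma$ be an
irreducible curve and let $x\in C$. Take a connected component of $S_x$ that
meets $S_0$. By lemma \ref{nozero} it contains a point where $\lambda\ne0$, and by
proposition \ref{criterion} it contains a point where $\lambda=0$. So
$S_x\setminus\{\lambda=0\}$ is infinite. This holds for every $x\in C$, and hence
there is an irreducible closed set $Z\subset S$ with $q(Z)=C$ and $\dim Z\ge2$ on
which $\lambda$ is not identically zero.

If $p(Z)=Y$, then $Z=S_0$ by the first assertion of lemma \ref{nozero}. This is
impossible since $q(S_0)=X$. As $Z$ is finite over $p(Z)\times C$, we conclude
that $p(Z)$ is a curve and that $Z$ maps onto $p(Z)\times C$. Lemma \ref{product}
(i) gives $K_X\cdot C\ge0$.

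Thus $\Sigma\ne X$, and $\Sigma$ contains no curve of negative canonical degree.
By lemma \ref{negative}, $\Sigma=\emptyset$, and $\Phi$ is an equivalence.
\end{proof}

\bigskip
\section{Remarks}
\label{remarks}
\medskip

\begin{rem}
Without the assumption $X\simeq Y$ the image of $\Phi$ need not contain any
skyscraper sheaf. Let $X$ be the blow-up of $Y=\mathbb P^2$ at the nine base
points of a general pencil of cubics, and let $E$ be an exceptional curve. It is
a section of the elliptic fibration of $X$. Let $\Phi$ be the pull-back followed
by the Fourier--Mukai transform along the fibres. Then $\cA$ contains the
transform of $\OO_E(-1)$, which is a line bundle up to shift. So $\Sigma=X$. Here
$\dim S_0=3$, and $\lambda$ vanishes over the nine base points. This is the
configuration met in the proof of lemma \ref{dimension2}.
\end{rem}

\begin{rem}
Sections \ref{prelim}--\ref{semi} are valid in all dimensions. The restriction
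to surfaces comes from section \ref{complexes}. Lemma \ref{mukai} depends on the
vanishing of $\Ext^3$ between sheaves. Lemma \ref{negative} depends on the fact
that, near a curve, a line bundle of nonnegative degrees is effective up to a
topologically trivial twist. We have no substitute for either of them in
dimension three.
\end{rem}

\end{document}
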